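\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Jac}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\Mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Missing squares: A metaplectic obstruction for continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain and Kontorovich conjectured a local-global principle for denominators of continued fractions whose partial quotients lie in a finite alphabet of Hausdorff dimension greater than $1/2$. They later extended it to traces and to all other linear functionals. Rickards and Stange disproved the extended conjecture using a specially chosen functional.

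We disprove the original conjecture on denominators, and also the conjecture on traces. For the alphabet $\{1,13,25,\ldots,601\}$ and every odd $m$, the integer $9m^2$ is not a denominator and $9m^2+2$ is not a trace, although both pass every congruence test. The obstruction comes from a double cover of $GL_2(\ZZ/4)$. We classify the alphabets on which this cover imposes a constraint, and show that it imposes none on non-elementary subgroups of $SL_2(\ZZ)$.
\end{abstract}
\maketitle

\section*{Preliminaries}

\subsection{Introduction}
Let $A$ be a finite set of at least two positive integers, which we call an \emph{alphabet}. To a word $(a_1,\ldots,a_n)$ in $A$ one attaches a matrix and a fraction:
$$\Mat{\alpha}{b}{c}{d}=\Mat{0}{1}{1}{a_1}\cdots\Mat{0}{1}{1}{a_n},\qquad \frac bd=[0;a_1,\ldots,a_n].$$
These matrices form a semigroup $S_A$. Those of even length form a subsemigroup $\Gamma_A\subset SL_2(\ZZ)$. We study the sets of denominators and traces,
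$$D_A=\{d(\gamma):\gamma\in S_A\},\qquad T_A=\{\tr\gamma:\gamma\in\Gamma_A\}.$$
An integer is \emph{admissible} for $D_A$ if, for every $q\geq1$, it is congruent modulo $q$ to an element of $D_A$. Admissibility for $T_A$ is defined likewise. Let $\delta_A$ be the Hausdorff dimension of the set of infinite continued fractions with partial quotients in $A$.

Generalizing a conjecture of Zaremba, Hensley \cite{Hen} predicted that $D_A$ contains all large integers when $\delta_A>1/2$. Bourgain and Kontorovich \cite{BK} noticed that congruences can prevent this. They proved that $D_A$ contains almost all admissible integers when $\delta_A$ is close enough to $1$, and conjectured a positive answer to the following.

\begin{question}\label{QD}
If $\delta_A>1/2$, does $D_A$ contain every sufficiently large admissible integer?
\end{question}

In \cite{BK4}, motivated by McMullen's problem on bounded periodic continued fractions in a fixed real quadratic field, they made the same prediction for traces. There it is a case of a conjecture about arbitrary linear functionals on $\Gamma_A$.

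\begin{question}\label{QT}
If $\delta_A>1/2$, does $T_A$ contain every sufficiently large admissible integer?
\end{question}

Three earlier results bear directly on ours.
\begin{enumerate}
\item Haag, Kertzer, Rickards and Stange \cite{HKRS} discovered that reciprocity laws can defeat a local-global principle for a thin orbit, in the case of Apollonian packings.
\item Rickards and Stange \cite{RS}, in the work closest to ours, found such obstructions for semigroups in $SL_2(\ZZ)$. They showed that $[0;a_1,\ldots,a_n,1,1,2]$ never has a square denominator when all $a_i$ are divisible by $4$. This refutes the conjecture of \cite{BK4} for a functional determined by the tail $(1,1,2)$. The idea of excluding squares by controlling a Jacobi symbol is theirs.
\item Girstmair \cite{Gir} showed that the Jacobi symbols of the convergents of a continued fraction depend only on the partial quotients modulo $4$.
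\end{enumerate}

The example of \cite{RS} does not answer Questions \ref{QD} and \ref{QT}. Its letters preserve the Jacobi symbol, and the value $-1$ is supplied by the tail, which lies outside the alphabet. Without a tail, the symbol starts at $+1$ and cannot be $-1$ throughout. We therefore use letters under which the symbol \emph{oscillates} with the length of the word, together with an odd prime which detects that length modulo $4$.

Both questions then have a negative answer (Theorems \ref{Denominators} and \ref{Traces}, and Corollary \ref{Main}). Every positive odd integer belongs to an alphabet for which both fail, and the alphabet $\{1,13,25,\ldots,601\}$ is an explicit example.

We also determine how far the mechanism reaches. Theorem \ref{Classification} lists exactly those alphabets on which the Jacobi symbol is determined by congruences. No alphabet containing $1$ and $2$ is on the list, so the conjectures of Zaremba and McMullen are not affected. Theorem \ref{Groups} shows that the symbol is never so determined on an orbit of a non-elementary \emph{subgroup} of $SL_2(\ZZ)$. These two results exclude this particular obstruction; they do not establish a local-global principle.

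\subsection{Notation}
Vectors are columns, though we write them as pairs. Let $V^+$ be the set of coprime pairs of nonnegative integers, and $V_4$ the set of the twelve vectors in $(\ZZ/4)^2$ having an odd coordinate. Put
$$w=\Mat0110,\quad e=\Mat1011,\quad f=wew=\Mat1101,\quad g_a=e^aw=\Mat011a.$$
Let $G^+$ be the monoid of matrices in $GL_2(\ZZ)$ with nonnegative entries. It acts on $V^+$, and by the Euclidean algorithm it is generated by $w$ and $e$. The \emph{modulus} $M$ of an alphabet is the greatest common divisor of the differences of its letters.

\subsection{Jacobi symbols}
We use quadratic reciprocity and its two supplements. We also use the following standard consequence: if $x$ is a positive multiple of $4$, then $\Jac xy$ depends only on the class modulo $x$ of the positive odd integer $y$. For $(x,y)\in V^+$, define
$$J(x,y)=\Jac xy\ \text{ if $y$ is odd},\qquad J(x,y)=\Jac yx\ \text{ if $y$ is even}.$$
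In particular $J(1,0)=J(0,1)=1$.

\section{A double cover of $GL_2(\ZZ/4)$}

The cover constructed here is a finite form of the metaplectic group. Propositions \ref{Signs} and \ref{Central} are versions of known facts, going back to Kubota \cite{Kub} and appearing in this setting in \cite{Gir} and \cite{RS}. We give proofs, since we need the exact signs.

\subsection{Signed vectors}

\begin{proposition}\label{Signs}
Let $v\in V^+$. Then:
\begin{enumerate}
\item $J(wv)=-J(v)$ if and only if $v\equiv(3,3)$ modulo $4$.
\item $J(ev)=-J(v)$ if and only if $v\equiv(3,0)$, $(3,3)$ or $(2,1)$ modulo $4$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $v=(x,y)$. The first claim follows from the definition when a coordinate is even, and from reciprocity otherwise.

We have $ev=(x,y+x)$. Suppose $x$ is odd. Then $\Jac yx$ is unchanged by $e$, and it equals $J(v)$ except when $v\equiv(3,3)$. So the sign changes exactly when $v$ or $ev$ is congruent to $(3,3)$, that is, when $v\equiv(3,3)$ or $(3,0)$.

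If $4\mid x$, the sign does not change, by periodicity (or trivially, if $x=0$). Finally, let $x=2k$ with $k$ odd. Then
$$\Jac xy=(-1)^{(y^2-1)/8}(-1)^{(k-1)(y-1)/4}\Jac yk.$$
Replacing $y$ by $y+2k$ multiplies this by
$$(-1)^{(y+k)/2}(-1)^{(k-1)/2}=-(-1)^{(y-1)/2},$$
which is $-1$ exactly when $y\equiv1\pmod4$.
\end{proof}

\begin{definition}
Let $\Omega=V_4\times\{\pm1\}$, and let $z$ be the permutation of $\Omega$ reversing the sign. Let $\tilde w$ and $\tilde e$ act on $V_4$ by $w$ and $e$, reversing the sign at the vectors listed in Proposition \ref{Signs}. Let $\tilde G$ be the finite group they generate.
\end{definition}

Every element of $\tilde G$ commutes with $z$. For $v\in V^+$, put $\sigma(v)=(v\bmod4,J(v))$. Writing $\gamma\in G^+$ as a word in $w$ and $e$ gives an element $\tilde\gamma\in\tilde G$ with
\begin{equation}\label{Equivariance}
\sigma(\gamma v)=\tilde\gamma\,\sigma(v)\quad\text{for all }v\in V^+.
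\end{equation}
Since $V^+$ maps onto $V_4$, this identity determines $\tilde\gamma$. Hence $\gamma\mapsto\tilde\gamma$ is a homomorphism of monoids. It is surjective because $\tilde G$ is finite.

\begin{proposition}\label{Relations}
Let $r=f^2e^{-1}$ and $\tilde r=\tilde f^2\tilde e^{-1}$. Then $r^2=-1$ in $SL_2(\ZZ)$, and in $\tilde G$ we have
$$\tilde e^4=1,\qquad \tilde r^4=z.$$
\end{proposition}
\begin{proof}
Apply $e$ four times to $(x,y)\in V_4$. If $x=0$ or $1$, no sign change occurs. If $x=3$, we pass once through each of $(3,0)$ and $(3,3)$. If $x=2$, we pass twice through $(2,1)$. Thus $\tilde e^4=1$.

We have $r(x,y)=(2y-x,y-x)$, so $r^2=-1$. By Proposition \ref{Signs}, $\tilde e^{-1}$ reverses the sign exactly at $(3,3)$, $(3,2)$ and $(2,3)$. Next, $\tilde f^2$ reverses it exactly when $y=2$. Indeed, for odd $y$ the symbol $\Jac xy$ is unchanged by $f^2$, and for even $y$ one uses $\tilde f^2=\tilde w\tilde e^2\tilde w$. Therefore $\tilde r$ reverses the sign exactly at
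$$(3,3),\quad(3,2),\quad(2,3),\quad(1,3),\quad(3,1).$$
The orbits of $r$ on $V_4$ are
\begin{gather*}
\{(1,0),(3,3),(3,0),(1,1)\},\qquad\{(0,1),(2,1),(0,3),(2,3)\},\\
\{(1,2),(3,1),(3,2),(1,3)\}.
\end{gather*}
They contain one, one and three of the listed vectors, respectively. So $\tilde r^4=z$.
\end{proof}

\subsection{The central extension}

\begin{proposition}\label{Central}
The action on $V_4$ gives a central extension
$$1\rightarrow\{1,z\}\rightarrow\tilde G\rightarrow GL_2(\ZZ/4)\rightarrow1.$$
\end{proposition}
\begin{proof}
The matrices $w$ and $e$ generate $GL_2(\ZZ/4)$, and $z\in\tilde G$ by Proposition \ref{Relations}. Let $\gamma\in G^+$ be congruent to $1$ modulo $4$, with bottom row $(c,d)$. Then $\det\gamma=1$. We must show that $J(\gamma v)J(v)$, which depends only on the class of $v$ in $V_4$, is constant.

If $c=0$, then $\gamma$ is a power of $f^4$ and $\tilde\gamma=1$. So let $c>0$. A class with odd second coordinate has a representative $(x,y)\in V^+$ with $y$ prime to $c$. Put $(x',y')=\gamma(x,y)$. Then
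$$cx\equiv y'\pmod y,\qquad cx'\equiv-y\pmod{y'},\qquad y'\equiv dy\pmod c,$$
and $c,y,y'$ are pairwise coprime. As $y'\equiv y\pmod4$, reciprocity gives $\Jac{y'}{y}\Jac{-y}{y'}=1$. Hence
$$\Jac xy\Jac{x'}{y'}=\Jac cy\Jac c{y'}=\Jac cd.$$
So the sign is constant on classes with odd second coordinate. Applying this to $w\gamma w$ shows that it is constant on classes with odd first coordinate. The class $(1,1)$ is of both kinds.
\end{proof}

\begin{corollary}\label{MinusOne}
If $\gamma\in G^+$ and $\gamma\equiv-1\pmod4$, then $\tilde\gamma^2=z$.
\end{corollary}
\begin{proof}
The element $\tilde\gamma$ equals $\tilde r^2$ or $z\tilde r^2$.
\end{proof}

\subsection{Odd letters}
Since $\tilde e^4=1$, the element $\tilde g_a$ depends only on $a$ modulo $4$.

\begin{proposition}\label{Oscillation}
Let $a$ be odd. Then $g_a$ has order $6$ modulo $4$, and $\tilde g_a^6=z$. If $a_1\equiv\cdots\equiv a_k\equiv a\pmod4$, and
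$$(x,y)=g_{a_1}\cdots g_{a_k}(1,0),$$
then $y$ is odd exactly when $3\nmid k$. If $4\mid k$ and $3\nmid k$, then $\Jac xy=-1$.
\end{proposition}
\begin{proof}
We have $\tilde g_1=\tilde e\tilde w$ and $\tilde g_3=\tilde e^{-1}\tilde w$. Proposition \ref{Signs} gives the following values of $\tilde g_a^k\sigma(1,0)$. The signs are the same in the two cases.
$$\begin{array}{c|ccccccc}
k&0&1&2&3&4&5&6\\ \hline
a\equiv1&(1,0)&(0,1)&(1,1)&(1,2)&(2,3)&(3,1)&(1,0)\\
a\equiv3&(1,0)&(0,1)&(1,3)&(3,2)&(2,1)&(1,1)&(1,0)\\
\text{sign}&+&+&+&+&-&-&-
\end{array}$$
Thus $g_a^6$ fixes both $(1,0)$ and $g_a(1,0)=(0,1)$ modulo $4$. By Proposition \ref{Central} and the last column, $\tilde g_a^6=z$. The sign is therefore $-1$ for $k\equiv4$ and $k\equiv8$ modulo $12$. Now apply \eqref{Equivariance}.
\end{proof}

\section{Signs and congruences}

Fix an alphabet $A$ of modulus $M$, and a letter $a\in A$. Write $g=g_a$. Throughout this section, $q$ denotes a positive multiple of $4$.

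\subsection{The closure of the semigroup}
Let $H_q$ be the image of $S_A$ in $GL_2(\ZZ/q)\times\tilde G$ under $\gamma\mapsto(\gamma,\tilde\gamma)$. Being a nonempty subsemigroup of a finite group, $H_q$ is a group. Since $g_{a'}g_a^{-1}=e^{a'-a}$, and likewise in $\tilde G$, it contains $(e,\tilde e)^M$.

\begin{proposition}\label{Closure}
Suppose that $4\mid M$ and $M\mid q$. Let $\gamma\in SL_2(\ZZ/q)$ be congruent to $1$ modulo $M$. For every prime $\ell$ dividing $\gcd(a,M)$, suppose also that $\gamma$ is trivial modulo the $\ell$-part of $q$. Then $(\gamma,1)\in H_q$.
\end{proposition}
\begin{proof}
Since $\tilde e^M=1$, the group $H_q$ contains $(u,1)$ for $u=e^M$, $g^{-1}e^Mg$ and $ge^Mg^{-1}$. These are the matrices $1+MN$, where $N$ is one of
$$\Mat0010,\qquad\Mat0100,\qquad\Mat{-a}{1}{-a^2}{a}.$$
In each case $N^2=0$. By the Chinese remainder theorem, the component of $1+MN$ at a prime power $\ell^j$ exactly dividing $q$ is itself a power of $1+MN$. So we may treat one prime at a time.

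If $\ell\nmid M$, the first two matrices $u$ generate $SL_2(\ZZ/\ell^j)$. Suppose that $\ell^h$ exactly divides $M$, with $h\geq1$ and $\ell\nmid a$. The three matrices $N$ span the matrices of trace zero over $\FF_\ell$. Hence, for $h\leq i<j$, the elements $1+\ell^iN$ generate the kernel of $SL_2(\ZZ/\ell^{i+1})\rightarrow SL_2(\ZZ/\ell^i)$. By successive approximation we obtain every element congruent to $1$ modulo $\ell^h$.
\end{proof}

\begin{corollary}\label{Local}
Suppose that $4\mid M$, $M\mid q$ and $\gcd(a,M)=1$. Let $\gamma\in GL_2(\ZZ/q)$ satisfy $\det\gamma=(-1)^n$ and $\gamma\equiv g^n\pmod M$. Then $\gamma$ is the reduction of an element of $S_A$. If $n$ is even, that element lies in $\Gamma_A$.
\end{corollary}
\begin{proof}
Apply the proposition to $g^{-n}\gamma$. The determinant modulo $q$ detects the parity of the length.
\end{proof}

\subsection{Classification}

\begin{definition}
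The alphabet $A$ is \emph{rigid} if, for some $q$, the symbol $J(b,d)$ of the second column of $\gamma\in S_A$ depends only on $\gamma$ modulo $q$.
\end{definition}

By Proposition \ref{Central}, the kernel of $H_q\rightarrow GL_2(\ZZ/q)$ lies in $\{(1,1),(1,z)\}$. So $A$ is rigid if and only if $(1,z)\notin H_q$ for some $q$. If $A$ is not rigid, then \emph{every} congruence class meeting $S_A$ contains elements of $S_A$ with either value of the symbol.

\begin{theorem}\label{Classification}
The alphabet $A$ is rigid if and only if one of the following holds:
\begin{enumerate}
\item All letters are even.
\item All letters are odd, $4\mid M$, and the order of $g$ modulo $M$ is divisible by $4$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose first that all letters are even. For $v=(x,y)\in V^+$ with exactly one odd coordinate $u$, consider $J(v)\Jac2u$. This quantity is invariant under $w$. Under $e^2$, both factors are unchanged unless $x\equiv2\pmod4$, in which case both change sign. So the quantity equals $1$ on $S_A\cdot(0,1)$, and $A$ is rigid with $q=8$.

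We may now take $a$ odd. Suppose that $4\nmid M$, and write $q=2^jq'$ with $q'$ odd. Choose a common multiple $k$ of $M$ and $q'$ with $k\equiv2\pmod{2^j}$. In $H_q$, put
$$\epsilon=(e,\tilde e)^k,\quad h=(g,\tilde g),\quad\phi=h^{-1}\epsilon h,\quad\psi=\epsilon^{(1-a)/2}\,h\epsilon h^{-1}\,\epsilon^{(a-1)/2}.$$
The elements $\epsilon,\phi,\psi$ are trivial modulo $q'$. Modulo $2^j$ they equal $e^2$, $f^2$ and $ef^2e^{-1}$, and in $\tilde G$ they equal the same words in $\tilde e$ and $\tilde f$. Hence $\phi\epsilon^{-1}\psi$ equals $r^2$ modulo $2^j$, and equals $\tilde r^2$ in $\tilde G$. By Proposition \ref{Relations}, its square is $(1,z)$. So $A$ is not rigid.

Finally suppose that $4\mid M$, and let $o$ be the order of $g$ modulo $M$. By Proposition \ref{Oscillation}, $6\mid o$. A word of length $n$ has image $(g^n,\tilde g^n)$ in $H_M$. If $12\mid o$, then $g^n\equiv1\pmod M$ forces $\tilde g^n=1$, and $A$ is rigid.

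Otherwise $o\equiv6\pmod{12}$. Let $q$ be any multiple of $M$. Choose an odd $k$ such that $g^{ok}$ is trivial modulo the $\ell$-part of $q$, for each odd prime $\ell\mid M$. This is possible since $g^o$ has $\ell$-power order there. Then $(g^{ok},z)\in H_q$, while $(g^{ok},1)\in H_q$ by Proposition \ref{Closure}. So $(1,z)\in H_q$, and $A$ is not rigid.
\end{proof}

\begin{example}
An alphabet with letters of both parities is never rigid. An alphabet of modulus $12$ containing $1$ is rigid, since $g_1$ has order $24$ modulo $12$.
\end{example}

\subsection{Groups}
Rigidity is a feature of semigroups. In the next statement, the hypothesis on the limit set serves only to bring the orbit into the quadrant where $J$ is defined.

\begin{theorem}\label{Groups}
Let $\Gamma\subset SL_2(\ZZ)$ be a non-elementary subgroup whose limit set contains a line through the open positive quadrant. For every primitive $v\in\ZZ^2$ and every $q$, there exist $v',v''\in\Gamma v\cap V^+$ with
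$$v'\equiv v''\equiv v\pmod q,\qquad J(v')=-J(v'').$$
\end{theorem}
\begin{proof}
Let $\Delta$ be the kernel of $\Gamma\rightarrow SL_2(\ZZ/q)$. It is non-elementary and has the same limit set as $\Gamma$.

We first find a hyperbolic element of negative trace in $\Delta$. Take hyperbolic $X,Y\in\Delta$ with positive eigenvalues and no common eigenline. Replacing $Y$ by $Y^kXY^{-k}$ for large $k$, we may suppose that their axes do not cross. In an eigenbasis for $X$, the eigenlines of $Y$ are then spanned by $(u,1)$ and $(u',1)$ with $uu'>0$. Let $\lambda,\mu$ be the larger eigenvalues of $X,Y$. The two limits of $(\lambda\mu)^{-n}\tr(X^nY^{\pm n})$ are $u/(u-u')$ and $-u'/(u-u')$. One of these is negative, which yields the desired element $\gamma$.

The group $\Delta$ acts minimally on its limit set. After conjugating $\gamma$, we may therefore assume that its attracting line passes through the open positive quadrant. Both eigenlines are irrational. Choose $P\in G^+$ whose columns are Farey neighbours on either side of the attracting line, so close that the cone $C$ they span meets the repelling line only at $0$.

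The matrix $-\gamma$ has positive eigenvalues, so it maps $C$ into itself. Thus $\gamma_0=-P^{-1}\gamma P$ lies in $G^+$, and $\gamma_0\equiv-1\pmod4$. For large $k$, one of $\gamma^kv$ and $\gamma^{k+1}v$ lies in $C$. Call it $v'=Pv_0$, with $v_0\in V^+$, and put $v''=\gamma^2v'=P\gamma_0^2v_0$. Corollary \ref{MinusOne} gives $\sigma(v'')=z\,\sigma(v')$.
\end{proof}

\section{Counterexamples}

In this section $a$ is a positive odd integer and $p$ is a prime dividing $a^2+2$. Thus $p$ is odd and $p\nmid a$. We let $A$ be any alphabet containing $a$, with modulus $M=4p$.

Put $g=g_a$. The matrix $g^2$ has determinant $1$ and trace $a^2+2$, so
$$g^4\equiv-1\pmod p.$$
The lower left entries of $g$, $g^2$ and $g^3$ are $1$, $a$ and $a^2+1$, all prime to $p$. Writing $x_k$ for the lower left entry of $g^k$, we conclude that
\begin{equation}\label{Clock}
p\mid x_k\iff4\mid k,\qquad\text{and}\qquad p\mid\tr g^k\ \text{ if }k\equiv2\pmod 4.
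\end{equation}
Note that $x_k$ is also the lower right entry of $g^{k-1}$.

\subsection{Denominators}

\begin{theorem}\label{Denominators}
For every odd $m$, the integer $p^2m^2$ is admissible for $D_A$, but does not belong to $D_A$.
\end{theorem}
\begin{proof}
Put $d=p^2m^2$. Suppose that $(b,d)$ is the second column of $g_{a_1}\cdots g_{a_n}\in S_A$. Then
$$(b,d)=g_{a_1}\cdots g_{a_n}g_a(1,0),$$
a product of $k=n+1$ factors, each congruent to $g$ modulo $4p$. Since $p\mid d$, we have $4\mid k$ by \eqref{Clock}. Since $d$ is odd, $3\nmid k$. Proposition \ref{Oscillation} now gives $\Jac bd=-1$. This is impossible, as $d$ is a square.

For admissibility, take $k=8$ if $a\equiv1\pmod4$, and $k=4$ if $a\equiv3\pmod4$. By the table in Proposition \ref{Oscillation}, $x_k\equiv1\pmod4$. By \eqref{Clock}, $p\mid x_k$. Hence $d\equiv x_k\pmod{4p}$.

Let $q$ be a multiple of $4p$. For each prime $\ell\mid q$, we construct a matrix over $\ZZ_\ell$ with determinant $-1$ and lower right entry $d$.
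\begin{itemize}
\item For $\ell=2$, keep the off-diagonal entries of $g^{k-1}$ and solve for the upper left entry. This is possible since $d$ is a unit.
\item For $\ell=p$, keep the top row of $g^{k-1}$ and solve for the lower left entry. The upper right entry is a unit, because $p\mid x_k$.
\item For other $\ell$, take $g_d$.
\end{itemize}
Together these give a matrix modulo $q$ which is congruent to $g^{k-1}$ modulo $4p$. By Corollary \ref{Local}, it is the reduction of an element of $S_A$.
\end{proof}

\subsection{Traces}

\begin{theorem}\label{Traces}
For every odd $m$, the integer $p^2m^2+2$ is admissible for $T_A$, but does not belong to $T_A$.
\end{theorem}
\begin{proof}
Put $s=pm$ and $t=s^2+2$. Suppose that a word of even length $n$ has matrix $\left(\begin{smallmatrix}\alpha&b\\c&d\end{smallmatrix}\right)$, of trace $t$. Since $p\nmid t$, we have $4\mid n$ by \eqref{Clock}. Since $g^3\equiv1\pmod2$ and $t$ is odd, $3\nmid n$. Applying Proposition \ref{Oscillation} to the first column, we find that $c$ is odd and $\Jac{\alpha}{c}=-1$.

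On the other hand, $\alpha d-bc=1$ gives
$$\alpha s^2=\alpha(\alpha+d-2)=(\alpha-1)^2+bc.$$
Let $\ell$ be a prime factor of $c$. If $\ell\nmid s$, this identity shows that $\alpha$ is a square modulo $\ell$. If $\ell\mid s$, it shows that $\alpha\equiv1\pmod\ell$. As $\alpha$ is prime to $c$, we obtain $\Jac{\alpha}{c}=1$, a contradiction.

For admissibility, we construct matrices over $\ZZ_\ell$ with determinant $1$ and trace $t$. Modulo $4$, the matrix $g^8\equiv g^2$ has trace $3\equiv t$ and odd upper right entry. So for $\ell=2$ we keep the top row of $g^8$ and solve for the bottom row. For $\ell=p$, where $g^8\equiv1$, and for the remaining $\ell$, we take respectively
$$\Mat{1}{p}{pm^2}{1+p^2m^2}\qquad\text{and}\qquad\Mat{0}{-1}{1}{t}.$$
For any multiple $q$ of $4p$, the resulting matrix modulo $q$ is congruent to $g^8$ modulo $4p$. By Corollary \ref{Local}, it is the reduction of an element of $\Gamma_A$.
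\end{proof}

\subsection{Dimension}
It remains to arrange that $\delta_A>1/2$. We use a standard bound \cite[Proposition 9.7]{Fal}. Suppose that finitely many contractions $\psi_i$ of an interval satisfy $|\psi_i(x)-\psi_i(y)|\geq\rho_i|x-y|$ with $\rho_i>0$, and that their attractor is the disjoint union of its images. Then its Hausdorff dimension is at least the solution $s$ of $\sum\rho_i^s=1$.

\begin{proposition}\label{Dimension}
Let $B$ be a finite set of words in $A$, each ending in a letter greater than $1$, and none an initial segment of another. Write $(c_\beta,d_\beta)$ for the bottom row of the matrix of $\beta\in B$. If
$$\sum_{\beta\in B}\frac1{c_\beta+d_\beta}>1,$$
then $\delta_A>1/2$.
\end{proposition}
\begin{proof}
The M\"obius transformation of $\beta$ acts on $[0,1]$ by prefixing $\beta$ to a continued fraction. Its derivative has absolute value between $(c_\beta+d_\beta)^{-2}$ and $d_\beta^{-2}<1$. The attractor consists of irrational numbers with partial quotients in $A$. Its images are disjoint, by uniqueness of continued fraction expansions. Apply the bound with $\rho_\beta=(c_\beta+d_\beta)^{-2}$.
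\end{proof}

\begin{corollary}\label{Main}
For all sufficiently large $n$, the alphabet
$$A=\{a,\ a+4p,\ a+8p,\ \ldots,\ a+4np\}$$
has $\delta_A>1/2$. Each of $D_A$ and $T_A$ omits at least $\sqrt N/(2p)-O(1)$ admissible integers up to $N$. In particular, the answer to Questions \ref{QD} and \ref{QT} is no.
\end{corollary}
\begin{proof}
Apply Proposition \ref{Dimension} to the one-letter words $a+4pi$, $1\leq i\leq n$, using the divergence of $\sum_i(a+4pi+1)^{-1}$. The rest follows from Theorems \ref{Denominators} and \ref{Traces}.
\end{proof}

\subsection{The simplest example}
Take $a=1$ and $p=3$, and let
$$A=\{1+12i:0\leq i\leq50\}=\{1,13,25,\ldots,601\}.$$
Let $B$ consist of the words formed by $j$ ones followed by $1+12i$, for $0\leq j\leq7$ and $1\leq i\leq50$. In terms of the Fibonacci numbers, such a word has
$$c_\beta+d_\beta=(12i+2)F_{j+1}+F_j\leq(12i+3)F_{j+1}.$$
Consequently
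$$\sum_{\beta\in B}\frac1{c_\beta+d_\beta}\ \geq\ \sum_{j=1}^{8}\frac1{F_j}\cdot\int_1^{51}\frac{dx}{12x+3}\ >\ 3.28\cdot\frac{\log41}{12}\ >\ 1.$$
Thus $\delta_A>1/2$. The integers $9,81,225,441,\ldots$ are all admissible for $D_A$, and none is a denominator. The integers $11,83,227,443,\ldots$ are all admissible for $T_A$, and none is a trace.

\begin{remark}
In McMullen's problem, the relevant traces are those of units in a single real quadratic field. The failure already occurs along such a sequence. Let $\eta=(3+\sqrt{13})/2$, a unit of norm $-1$. For $k$ prime to $6$, the trace $s$ of $\eta^k$ is an odd multiple of $3$, and $\eta^{2k}$ has trace $s^2+2$. So for the alphabet above, infinitely many traces of units of $\QQ(\sqrt{13})$ are admissible for $T_A$ without belonging to it.
\end{remark}

\end{document}
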